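\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\sm}{\smallsetminus}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\pr}{pr}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\title{Leaves of bounded geometry in closed manifolds}
\author{Claude}
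\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every connected surface of bounded geometry is isometric to a leaf of a foliation of a closed manifold, with smooth leaves and continuous holonomy. The same is proved in all dimensions for manifolds of bounded geometry that have finite asymptotic dimension or nonpositive curvature.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s: intro}

A foliation $\FF$ of a smooth manifold $W$ is of class $C^{\infty,0}$ when its leaves are smoothly immersed and its plaques vary continuously in the $C^\infty$ topology. Its holonomy is only required to be continuous. The invariant foliations of Anosov systems are familiar examples. Such a pair $(W,\FF)$ is a $C^\infty$ foliated space \cite[Chapter~11]{CC} with Euclidean local transversals. It can be given a \emph{leafwise metric}, meaning Riemannian metrics on the leaves that vary continuously with all their derivatives.

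If $W$ is closed, then every leaf has \emph{bounded geometry}: its injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded. Let us call a connected Riemannian manifold $M$ \emph{realizable} if it is isometric to a leaf of a $C^{\infty,0}$ foliation of a closed smooth manifold $W$, for some leafwise metric. That leaf is then bi-Lipschitz diffeomorphic to $M$ for the metric induced by any Riemannian metric of $W$. So $M$ is also a leaf in the classical quasi-isometric sense.

\'Alvarez L\'opez and Barral Lij\'o proved that bounded geometry is the only restriction when the ambient space is allowed to be any compact foliated space \cite[Theorem~1.1]{AB}. Later they obtained totally disconnected transversals \cite{AB2}. The problem was originally raised for closed manifolds, where the best known results are obstructions. Our first theorem solves it in dimension two, in class $C^{\infty,0}$.

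\begin{thm}\label{t: surfaces}
Every connected Riemannian surface of bounded geometry is realizable, in a codimension bounded by an absolute constant. Moreover, given a positive lower bound for the injectivity radius and bounds for the curvature and its derivatives, a single closed foliated manifold with a leafwise metric realizes all open connected surfaces satisfying those bounds.
\end{thm}

In higher dimension we use a hypothesis on the large scale geometry. A metric space has \emph{asymptotic dimension} at most $d$ if, for every $R>0$, it is covered by $d+1$ families of uniformly bounded sets such that distinct sets of the same family are at distance greater than $R$ \cite{Gromov}.

\begin{thm}\label{t: asdim}
Every connected Riemannian manifold of bounded geometry with asymptotic dimension at most $d<\infty$ is realizable in codimension $5d+9$.
\end{thm}

This applies to every manifold of bounded geometry that has uniformly polynomial growth \cite{Papasoglu}, or is Gromov hyperbolic \cite{Roe}, or is coarsely quasi-isometric to a connected Lie group \cite{HP}. In particular it covers nonnegative Ricci curvature. It does not imply Theorem~\ref{t: surfaces}, because a surface of bounded geometry may coarsely contain expanders. Surfaces are treated by mapping their universal coverings to the hyperbolic $3$-space and using the next result.

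\begin{thm}\label{t: Hadamard}
Let $M$ be a connected Riemannian manifold of bounded geometry, and let $\widetilde M\to M$ be a regular covering with torsion-free group $\Gamma$. Suppose that $\Gamma$ acts isometrically on a Hadamard manifold $E$ of bounded geometry. Suppose also that there is a smooth equivariant map $u:\widetilde M\to E$, with bounded derivatives of every positive order, such that the preimages of unit balls have uniformly bounded volume. Then $M$ is realizable, in a codimension depending only on $\dim E$.
\end{thm}

Taking for $u$ the identity of the universal covering gives the following.

\begin{cor}\label{c: npc}
Every connected Riemannian manifold of bounded geometry and nonpositive sectional curvature is realizable.
\end{cor}

To pass from a foliated space to a manifold, it is not enough to embed a transversal in some $\R^q$ and extend the holonomy maps. The relations between them must continue to hold on a whole neighborhood. We obtain this from a structure called a \emph{slow system} (Definition~\ref{d: slow}). It is essentially a path of nonlinear flat connections on $M\times\R^m$ whose horizontal sections move away from the zero section more and more slowly, but always move away from it. The three theorems above follow from the next one.

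\begin{thm}\label{t: slow}
A connected Riemannian manifold of bounded geometry with a slow system of rank $m$ is realizable in codimension $5m+4$.
\end{thm}

Here is an outline of its proof. Near the zero section, the horizontal sections are defined over bounded pieces of $M$. After a perturbation, only finitely many kinds of pieces occur at each scale, and the kind of a piece can be recorded in $2m+1$ transverse coordinates. Gluing pieces with equal records gives nested manifolds $U_1\supset U_2\supset\cdots$ of the same dimension, each with a path of smooth foliations (Section~\ref{s: tower}). Their intersection is a compact foliated space with $M$ as a leaf. One more transverse coordinate allows us to assemble all those foliations into a single one (Section~\ref{s: limit}). Finally the ambient manifold is closed by doubling it and applying Thurston's existence theorem, which is only used in the smooth class (Section~\ref{s: realization}).

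Several ingredients have antecedents. Decorating $M$ with auxiliary functions and colorings is the method of \cite{AB,AB2}. Section~\ref{s: finite type} is in the spirit of Cheeger's finiteness theorem \cite{Cheeger} and of the approximation of foliated spaces by branched manifolds \cite{CHL}. Foliations obtained by infinitely many nested modifications were used by Clark and Hurder to embed solenoids \cite{CH}. The alternating use of two sets of coordinates is a form of Klee's trick \cite{Klee}. The maps of Theorem~\ref{t: Hadamard} are regular in the sense of \cite{BST}. For surfaces we use Epstein's map \cite{Epstein}, which plays here the role of the circle packings in \cite{BS}.

Theorem~\ref{t: surfaces} is sharp in two respects. First, it fails for $C^1$ foliations in every codimension, even up to quasi-isometry, by the entropy obstruction of Attie and Hurder \cite{AH}, which Zeghib adapted to surfaces \cite{Zeghib}. Second, it fails in codimension one, by the examples of Schweitzer \cite{Sch1,Sch2}. It may be regarded as a Riemannian counterpart of the theorem of Cantwell and Conlon that every surface is diffeomorphic to a leaf \cite{CaCo}, which answered a question of Sondow \cite{Sondow}. Unlike \cite{AB}, we do not claim that the leaf has trivial holonomy, and we do not treat all manifolds of bounded geometry in dimension greater than two.

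\section{Preliminaries}\label{s: prelim}

Smooth means $C^\infty$. The precise meaning of class $C^{\infty,0}$ is that the foliation has local parametrizations $B\times T\to W$, with $B\subset\R^n$ and $T\subset\R^q$ open, with the following properties. They are homeomorphisms onto open sets, they restrict to smooth immersions of the slices $B\times\{*\}$ into the leaves, and their derivatives of all orders in the variables of $B$ are jointly continuous. By the implicit function theorem with a continuous parameter, this class is preserved under pull-back by smooth maps transverse to the leaves.

\begin{lem}\label{l: metric}
A leafwise metric on a closed saturated subset of $W$ extends to a leafwise metric on $W$.
\end{lem}

\begin{proof}
In a chart $B\times T$, the given metric is a continuous map from a closed subset of $T$ to the convex set of Riemannian metrics on $B$. It extends to $T$ by Dugundji's theorem \cite{Dugundji}. Combine these extensions with a smooth partition of unity.
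\end{proof}

A smooth Haefliger structure $\gamma$ on a manifold $Q$ has a normal bundle $\nu$ and a differential $d\gamma:TQ\to\nu$. It is a foliation where $d\gamma$ is onto. We only need pull-backs of foliations by smooth maps, for which $d\gamma$ is the tangent map followed by the projection to the normal bundle.

\begin{thm}[Thurston \cite{Thurston}; see also {\cite[Theorem~1.2]{Meigniez}}]\label{t: Thurston}
Let $\gamma$ be a smooth Haefliger structure of codimension $q\ge2$ on a compact manifold $Q$. Suppose that some bundle epimorphism $TQ\to\nu$ equals $d\gamma$ near $\partial Q$. Then $Q$ has a smooth foliation of codimension $q$ that agrees with $\gamma$ near $\partial Q$.
\end{thm}

\begin{lem}\label{l: closing}
Let $\FF_0$ be a smooth foliation of codimension $q\ge1$ on a manifold $Z$, and let $\FF$ be a $C^{\infty,0}$ foliation that agrees with $\FF_0$ outside a compact set $C$. Then, for some open neighborhood $Z'$ of $C$, the foliation of $Z'\times S^1$ by the products of the leaves of $\FF$ with points extends to a $C^{\infty,0}$ foliation of codimension $q+1$ on a closed smooth manifold.
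\end{lem}

\begin{proof}
Take a proper smooth function $G:Z\to[-2,\infty)$, equal to $-2$ on $C$, with $0$ and $-1$ as regular values. Then $Q=\{\,(y,s)\in Z\times\R\mid G(y)+s^2=0\,\}$ is a closed manifold. Let $\pr:Q\times S^1\to Z\times S^1$ be the projection, and let $\gamma$ be the pull-back of the product of $\FF_0$ with the foliation of $S^1$ by points.

Choose a vector field $\mathbf n$ along $Q$, transverse to $Q$ and equal to $\partial_s$ where $s\ge1/2$. The map
\[
(\xi,a)\mapsto\xi+(a-ds(\xi))\,\mathbf n
\]
is an isomorphism $TQ\oplus\R\to(TZ\oplus\R)|_Q$. Identifying $\R$ with the tangent line of $S^1$, it gives an isomorphism $T(Q\times S^1)\to\pr^*T(Z\times S^1)$ that equals $\pr_*$ where $s\ge1/2$. So Theorem~\ref{t: Thurston} applies to $\gamma$ on $\{s\le1\}\times S^1$. The complement of this set is a copy of $Z'\times S^1$ with $Z'=\{G<-1\}$, and there we use $\FF$.
\end{proof}

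From now on, $(M,g)$ is a Riemannian $n$-manifold of bounded geometry. We write $C^\infty_b$ for the smooth maps that are bounded together with each of their derivatives. The metric coefficients in normal coordinates of small radius are uniformly $C^\infty_b$ \cite{Schick}. Only uniform bounds will be used, so $M$ is allowed to be the disjoint union of any family of connected manifolds with common bounds.

We often use that a graph of bounded degree can be colored with finitely many colors so that vertices of the same color are as far apart as desired. The next lemma is a variant of the construction in \cite[Proposition~7.1]{AB}.

\begin{lem}\label{l: immersion}
Consider a complete Riemannian $n$-manifold whose curvature is $C^\infty_b$, and a subset $A$ on which the injectivity radius has a positive lower bound. There is a $C^\infty_b$ map $f$ to $\R^N$, with $N$ depending only on $n$, that vanishes outside the $1/4$-neighborhood of $A$ and satisfies $|df(\xi)|\ge|\xi|$ at the points of $A$.
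\end{lem}

\begin{proof}
For small $r$, a maximal $r$-separated subset of $A$ splits into $10r$-separated classes, whose number depends only on $n$. Let $y_v$ denote normal coordinates at one of its points $v$. Let $\rho$ be a smooth function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Each class gives a map $\sum_v2\rho(|y_v|/r)\,y_v$ to $\R^n$, and these maps are the components of $f$.
\end{proof}

\section{Functions of finite type}\label{s: finite type}

\begin{lem}\label{l: shapes}
There are a $C^\infty_b$ map $f:M\to\R^N$, a number $s\in(0,1)$, and a finite family $\DD$ of compact smooth $n$-discs in $\R^N$, such that $f$ embeds every ball $B(x,s)$ into some disc of $\DD$, with uniform bi-Lipschitz constants.
\end{lem}

\begin{proof}
Let $f_0$ be given by Lemma~\ref{l: immersion} for $A=M$. Take $r>0$ so small that normal coordinates are almost isometric on balls of radius $20r$, and all maps $C^1$ close to $f_0$ are uniformly bi-Lipschitz embeddings on those balls. Let $V_1,\dots,V_c$ be $20r$-separated sets whose union is $r$-dense. By induction on $j$, we construct $f_j\in C^\infty_b$, as $C^1$ close to $f_0$ as desired, a number $s_j\in(0,r)$ and a family $\DD_j$, satisfying the conclusion for all $x$ within distance $r$ of $V_1\cup\dots\cup V_j$. We start with $\DD_0=\emptyset$.

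For $v\in V_{j+1}$, let $\phi_v$ be a normal parametrization at $v$, and put $F_v=f_j\circ\phi_v$ on $\{|y|\le10r\}$. For $\Sigma\in\DD_j$, put
\[
A_{v,\Sigma}=\{\,y\mid|y|\le5r,\ f_j(B(\phi_v(y),s_j))\subset\Sigma\,\}\;.
\]
Given $\eta>0$, split $V_{j+1}$ into finitely many classes with two properties. In each class the maps $F_v$ are $\eta$-close in the $C^2$ norm. For each $\Sigma$, the sets $A_{v,\Sigma}$ of a class are either all empty or $\eta$-close in the Hausdorff distance.

Choose a representative of each class. Let $\bar v$ be the representative of the class of $v$, let $\Sigma_{\bar v}$ be the image of $F_{\bar v}$, and let $\Pi$ be the nearest point projection to $\Sigma_{\bar v}$. Near $v$, define
\[
f_{j+1}=f_j+\rho_v\,(\Pi\circ f_j-f_j)\;,
\]
where $\rho_v$ is a fixed radial function, equal to $1$ on $B(v,2r)$ and supported in $B(v,3r)$. Elsewhere put $f_{j+1}=f_j$. This map is $C^\infty_b$, it tends to $f_j$ in the $C^1$ norm as $\eta\to0$, and it sends $B(v,2r)$ into $\Sigma_{\bar v}$. Add the discs $\Sigma_{\bar v}$ to $\DD_j$, and let $s_{j+1}=s_j/4$.

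It remains to see that $f_{j+1}=f_j$ on $B(x,s_j/4)$ whenever $f_j(B(x,s_j))\subset\Sigma\in\DD_j$. Let $\phi_v(y)\in B(x,s_j/4)\cap B(v,3r)$. The point $\phi_v^{-1}(x)$ is $\eta$-close to $A_{\bar v,\Sigma}$. Hence $f_j$ maps $B(\phi_{\bar v}(y),s_j/2)$ into $\Sigma\cap\Sigma_{\bar v}$. The image contains a ball of $\Sigma$ centered at $F_{\bar v}(y)$, with radius independent of $\eta$. The point $F_v(y)$ lies in $\Sigma$ and is $\eta$-close to $F_{\bar v}(y)$. For small $\eta$ it lies in that ball, and so it is fixed by $\Pi$.
\end{proof}

Fix such an $f$. Choose a linear function on $\R^N$ with only nondegenerate critical points on each disc of $\DD$. Let $\mu$ be its composite with $f$, scaled so that $|\mu|<1$. The norm $|d\mu|$ always refers to the metric induced by $f$.

Let $V\subset M$ be a maximal $s'$-separated set, with $s'$ much smaller than $s$. Consider small geodesic balls in the discs of $\DD$, with centers in a fine finite set and with a generic radius. Among these finitely many open discs we can choose $D_v$, for each $v\in V$, so that
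\[
f(B(v,2s'))\subset D_v\subset f(B(v,s/10))\;.
\]
Let $O_v\subset B(v,s/10)$ be the set that corresponds to $D_v$. By the choice of the radius, $|d\mu|$ has a positive lower bound on the boundaries of the sets $O_v$. Put $V(x)=\{\,v\mid x\in O_v\,\}$. Joining $v$ and $v'$ when $O_v\cap O_{v'}\ne\emptyset$ makes $V$ a graph of bounded degree, whose distance is denoted by $d_V$. For adjacent vertices, $f$ is injective on $O_v\cup O_{v'}$, and therefore
\begin{equation}\label{overlap}
f(O_v\cap O_{v'})=D_v\cap D_{v'}\;.
\end{equation}

\begin{defn}
Let $\psi$ be a map defined on $M\times K$, for some parameter space $K$. Its \emph{local expression} at $v$ is the map $\psi_v$ on $D_v\times K$ given by $\psi_v(f(x),\cdot)=\psi(x,\cdot)$ for $x\in O_v$. We say that $\psi$ is of \emph{finite type} if it has only finitely many different local expressions.
\end{defn}

Take balls of a small fixed radius around the critical points of $\mu$, in the metric induced by $f$. They are disjoint, and none of them meets the boundary of any $O_v$. Let $\kappa:M\to M$ be the smooth map that is the identity outside these balls, and collapses the concentric balls of half the radius to their centers by a fixed radial formula. Then $\kappa^{-1}(O_v)=O_v$, and the map induced by $\kappa$ on $D_v$ depends only on $D_v$. For some $\mu_0>0$, the map $\kappa$ is locally constant on
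\[
M_0=\{\,x\in M\mid|d\mu(x)|<2\mu_0\,\}\;.
\]

For each of the finitely many discs $D_v$, choose a nonnegative smooth function that is positive exactly on it. Lift these functions to the sets $O_v$, extend them by zero, divide them by their sum, and compose with $\kappa$. We get a uniformly $C^\infty_b$ partition of unity $\{\lambda_v\}$, locally constant on $M_0$, with $O_v=\{\lambda_v>0\}$. If $\Delta$ bounds the cardinalities of the sets $V(x)$, then the compact sets $O'_v=\{\lambda_v\ge1/\Delta\}$ cover $M$.

By \eqref{overlap}, a sum $\sum_v\lambda_v\,(a_v\circ f)$ is of finite type if the maps $a_v$, defined on $D_v\times K$, range in a finite set. This gives approximations of finite type. Indeed, let $\psi$ be $C^\infty_b$ on $M\times K$, where $K$ is a compact convex domain. Its local expressions form a precompact family in every $C^j$ norm. Replacing each $\psi_v$ with a nearby member $a_v$ of a finite subfamily, we approximate $\psi$ in the uniform $C^j$ norm by a map of finite type.

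\section{Slow systems}\label{s: slow}

Let $B(r)$ denote the open ball of center $0$ and radius $r$ in $\R^m$.

\begin{defn}\label{d: slow}
A \emph{slow system} of \emph{rank} $m$ on $M$ consists of positive numbers $r_0,r_1,\dots$ with $r_k\le r_{k-1}/4$, and smooth maps
\[
I:M\times\R^m\times[0,\infty)\to\R^m\;,\qquad\beta_k:M\times\R^m\times[k-1,k]\to[0,1]\quad(k\ge1)\;,
\]
with the following properties, where $I_t=I(\cdot,\cdot,t)$.
\begin{enumerate}[(i)]
\item\label{i: bounds} When $(z,t)$ ranges in a compact set, the maps $I(x,z,t)$ and $\beta_k(x,z,t)$ are $C^\infty_b$, and $\partial I/\partial z$ has a bounded inverse. Thus the level sets of $I_t$ are locally graphs of maps $x\mapsto z(x)$, called \emph{$t$-flat sections}.
\item\label{i: cutoff} $\beta_k=1$ where $|z|\le r_k$, and $\beta_k=0$ where $|z|\ge r_{k-1}/2$.
\item\label{i: slow} Consider the $t$-flat sections with $t\in[k-1,k]$, at the points where $|z(x)|\le r_{k-1}$. For each $j\ge1$, the $j$th derivatives of $z(x)$ and of $\beta_k(x,z(x),t)$ tend uniformly to $0$ as $k\to\infty$. Moreover $\partial\beta_k/\partial t$ tends uniformly to $0$.
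\item\label{i: escape} For each $k\ge1$ there is some $\delta_k>0$ such that the paths in $M\times B(r_k)$ on which $I_k$ varies by less than $\delta_k$ have projections to $M$ of uniformly bounded diameter.
\end{enumerate}
\end{defn}

\begin{prop}\label{p: asdim}
If $M$ has asymptotic dimension at most $d$, then it has a slow system of rank $m=d+1$.
\end{prop}

\begin{proof}
For $k\ge0$, let $R=k+3$. Write $M=M_1\cup\dots\cup M_m$, where each $M_i$ is a union of uniformly bounded sets at mutual distances greater than $4R$. Define $\phi_k:M\to[0,3]^m$ by
\[
\phi_{k,i}=\sum_v\max\{0,\min\{3,4-3\,d(v,M_i)/R\}\}\,\lambda_v\;.
\]
Then $\phi_{k,i}=3$ on $M_i$, and the components of $\{\phi_{k,i}>0\}$ are uniformly bounded. Since $\sum_v\lambda_v=1$, the derivatives of $\phi_k$ of any fixed positive order are $O(1/R)$.

Let $r_k=4^{-k}$. Take a smooth function $\psi$ supported in $(-1,1)$ with $\psi(0)=1$. Take also a smooth $\beta:\R^m\to[0,1]$ that equals $1$ on $B(1/4)$ and vanishes outside $B(1/2)$. Put
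\[
I(x,z,t)=z+\sum_k\psi(t-k)\,r_k\,\phi_k(x)\;,\qquad\beta_k(x,z,t)=\beta(z/r_{k-1})\;.
\]
Properties \eqref{i: bounds} and \eqref{i: cutoff} are clear. For $t\in[k-1,k]$, the derivatives of the $t$-flat sections are $O(r_{k-1}/k)$, which gives \eqref{i: slow}. If $I_k$ varies by less than $r_k$ on a path in $M\times B(r_k)$, then $\phi_k$ varies by less than $3$. So the projected path stays in a component of some set $\{\phi_{k,i}>0\}$, which gives \eqref{i: escape}.
\end{proof}

\begin{prop}\label{p: Hadamard}
Under the hypotheses of Theorem~\ref{t: Hadamard}, $M$ has a slow system whose rank depends only on $\dim E$.
\end{prop}

\begin{proof}
The flat sections will be rescalings of $x\mapsto\exp_{u(x)}^{-1}(e)$ for $e\in E$, stabilized so as to take values in a trivial bundle.

Since $u$ is Lipschitz, the preimage of an $R$-ball contains a bounded number of points of any $\inj_M$-separated set, with a bound depending on $R$. So its connected subsets have bounded diameter, and it contains a bounded number of points of each $\Gamma$-orbit. Thus $\Gamma$ acts properly on $E$, and also freely because it is torsion-free.

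Let $Y=\Gamma\backslash E$, and let $Y_R$ be the closed $R$-neighborhood of the image of $M$. The injectivity radius of $Y$ is bounded below on $Y_R$. Indeed, suppose that some $\gamma\ne1$ moves a point of $\ol B(u(x),R)$ by $\epsilon$. Then $u(\gamma^ix)$ lies in a fixed ball of radius $R+1$ for $0\le i\le1/\epsilon$, and this bounds $1/\epsilon$.

Apply Lemma~\ref{l: immersion} to $Y_1,Y_2\sm Y_1,Y_3\sm Y_2,\dots$, and add separately the maps in odd and in even positions. The two sums define an immersion $F:Y\to\R^m$ with $|dF(\xi)|\ge|\xi|$, which is $C^\infty_b$ on each $Y_R$. Here $m$ depends only on $\dim E$. Let $\nu$ be its normal bundle, and define
\[
\widehat F:\nu\to\R^m\;,\qquad\widehat F(y,\mathbf n)=F(y)+\delta(y)\,(1+|\mathbf n|^2)^{-1/2}\,\mathbf n\;.
\]
Here $\delta>0$ is $C^\infty_b$ and bounded below on each $Y_R$, and its product with the norm of the second fundamental form is at most $1/2$. Then $\widehat F$ is a local diffeomorphism, with uniform bounds on $\{y\in Y_R,\ |\mathbf n|\le R\}$.

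Let $x\in M$ have image $y\in Y$. Write each $Z\in\R^m$ as $dF(Z_1)+Z_2$, with $Z_1\in T_yY$ and $Z_2\in\nu_y$, and put $\|Z\|^2=|Z_1|^2+|Z_2|^2$. We have $|Z|/A\le\|Z\|\le|Z|$ for a constant $A\ge1$. Let $\Psi(x,Z)\in\nu$ be the parallel transport of $Z_2$ along the geodesic from $y$ to $\exp_y(Z_1)$. Since $Y$ has nonpositive curvature, $\widehat F\circ\Psi$ is a local diffeomorphism in the variable $Z$, with uniform bounds for bounded $Z$. Lift $x$ to $\widetilde M$ and put $e=\exp_{u(x)}(Z_1)\in E$. Then $e$ and $|Z_2|$ are locally constant on the level sets of $\widehat F\circ\Psi$.

Lifting each $v\in V(x)$ to a point near the lift of $x$, define
\[
\rho(x,Z)=\sum_v\lambda_v(x)\left(d_E(u(v),e)^2+|Z_2|^2\right)^{1/2}\;.
\]
Each square root differs from $\|Z\|$ by at most a constant $C_0>0$. So $\rho$ is smooth where $\rho>2C_0$. Along the level sets, the square roots are locally constant and differ from each other by at most $2C_0$. Hence the derivatives of $\rho$ along the level sets have bounds independent of $Z$. Moreover $s\mapsto\rho(x,sZ)$ is convex and $\|Z\|$-Lipschitz, and therefore
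\begin{equation}\label{Euler}
\left|Z\cdot\partial_Z\rho-\rho\right|\le C_0\;.
\end{equation}

Let $a=8A$ and $r_k=a^{-k}$. Let $C(R)$ be a nondecreasing bound for the derivatives of order at most $R$ of the maps $x\mapsto Z(x)$ whose graphs lie in level sets, at the points where $|Z|\le aR$. Choose a smooth function $R(t)\ge2aC_0$, with $0\le R'\le R$, that tends to infinity so slowly that $C(R(t))/a^t\to0$. Put $\Lambda(t)=a^tR(t)$, and define
\[
I(x,z,t)=\widehat F\circ\Psi(x,\Lambda(t)z)\;,\qquad
\beta_k(x,z,t)=\beta\left(\frac{\rho(x,\Lambda(t)z)}{\Lambda(t)\,r_k}\right)\;,
\]
where $\beta:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$.

Property \eqref{i: bounds} is clear. For $t\in[k-1,k]$ we have
\[
2C_0\le R(t)/a\le\Lambda(t)r_k\le R(t)\;,
\]
which gives \eqref{i: cutoff}. If $|z|\le r_{k-1}$, then $|\Lambda(t)z|\le aR(t)$. So, for large $k$, the $j$th derivatives of the $t$-flat sections are at most $C(R(t))/\Lambda(t)$. The derivatives of $\beta_k$ along them are $O(1/R(t))$, and so is $\partial\beta_k/\partial t$ by \eqref{Euler}. This proves \eqref{i: slow}.

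Finally, suppose that $I_k$ varies little enough on a path in $M\times B(r_k)$. By the uniform bounds on $\widehat F$, the image of the path in $\nu$ stays in a small ball. After lifting the path, $e$ stays in a unit ball of $E$, and so $u(x)$ stays in a ball of radius $R(k)+1$. The connected subsets of its preimage have bounded diameter, which proves \eqref{i: escape}.
\end{proof}

\begin{prop}\label{p: surfaces}
Every open connected surface of bounded geometry satisfies the hypotheses of Theorem~\ref{t: Hadamard} with $E=\Hyp^3$. The bounds for $u$ depend only on the geometric bounds of the surface.
\end{prop}

\begin{proof}
By uniformization, the universal covering $\widetilde M$ is conformal to $\C$ or to the unit disc, regarded as a subset of $\partial\Hyp^3$. The covering transformations are M\"obius or anti-M\"obius maps, so $\Gamma=\pi_1(M)$ acts isometrically on $\Hyp^3$. It is torsion-free because it acts freely and properly on a plane.

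For $x\in\widetilde M$, let $u(x)$ be the point of $\Hyp^3$ whose visual metric agrees with $g$ to first order at $x$ \cite{Epstein}. In a half-space model $\C\times\R^+$, the visual metric of $(a,s)$ is $2s\,|dw|/(|w-a|^2+s^2)$. So, if $g=e^{2\sigma}|dw|^2$, that point exists and is unique:
\begin{equation}\label{Epstein}
u(w)=\left(w+\frac{2\nabla\sigma}{e^{2\sigma}+|\nabla\sigma|^2},\ \frac{2e^\sigma}{e^{2\sigma}+|\nabla\sigma|^2}\right)\;.
\end{equation}
The definition does not depend on the model, and therefore $u$ is equivariant.

By bounded geometry, there are isothermal parametrizations $\phi_x$ from the unit disc into $B(x,1)$, with $\phi_x(0)=x$, whose logarithmic conformal factors are uniformly $C^\infty_b$. Each $\phi_x$ can be taken to be a univalent meromorphic function. Choose the half-space model so that $\phi_x(\zeta)=\zeta+O(\zeta^3)$. Then
\[
1/\phi_x(\zeta)=1/\zeta+\sum_{j\ge1}b_j\zeta^j\;,
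\]
with $|b_j|\le1$ by the area theorem. So $|\phi_x|<1$ on $\{|\zeta|\le1/3\}$. Hence $\phi_x^{-1}$ is defined on a fixed disc $\{|w|<c\}$, on which $\sigma$ is uniformly $C^\infty_b$. By \eqref{Epstein}, the derivatives of $u$ at $x$ have uniform bounds.

It also follows that $B(x,1)$, which contains that disc, has visual area at least some $c'>0$ from every point of $B(u(x),1)$. The total visual area is $4\pi$. So a $2$-separated subset of the preimage of a unit ball has at most $4\pi/c'$ points, and this bounds the volume of that preimage.
\end{proof}

\begin{lem}\label{l: finite type system}
If $M$ has a slow system, then it has one of the same rank such that $I$ and each $\beta_k$ are of finite type when $(z,t)$ ranges in a compact set, and are locally independent of $x$ on $M_0$.
\end{lem}

\begin{proof}
Apply the approximation of Section~\ref{s: finite type} to each $\beta_k$; this preserves \eqref{i: cutoff}. Apply it also to $I$, using a partition of unity in the variables $(z,t)$. On each set $M\times B(r_{k-1})\times[k-1,k]$, the errors can be made as small as desired in the $C^{k+1}$ norm. So \eqref{i: bounds}, \eqref{i: slow} and \eqref{i: escape} are preserved too. Finally compose with $\kappa$ in the variable $x$. This replaces each flat section $z$ with $z\circ\kappa$, and it preserves all four properties and the finite type.
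\end{proof}

\section{A tower of smooth foliations}\label{s: tower}

Fix a slow system as in Lemma~\ref{l: finite type system}, and let $l=2m+1$.

For each $k\ge1$, take a locally finite cover of $\R^m$ by open sets $Q_{k,\alpha}$ of diameter less than $\delta_k$, with multiplicity at most $m+1$. Let $\{\psi_{k,\alpha}\}$ be a subordinate smooth partition of unity. A \emph{cell} of level $k$ is a connected component $C$ of one of the sets
\[
\{\,(x,z)\in M\times B(r_k)\mid I_k(x,z)\in Q_{k,\alpha}\,\}\;,
\]
together with its index $\alpha=\alpha(C)$. Its \emph{block} $B_C\subset V$ consists of the vertices within $d_V$-distance $k+3$ of some $v$ such that $O_v$ meets the projection of $C$. By Definition~\ref{d: slow}-\eqref{i: escape}, the blocks of each level have uniformly bounded diameter.

We now define \emph{labelings} $\ell_k$ of $V$ ($k\ge0$), each with finitely many values, and maps of finite type $\hat f$ and $\omega_k$ ($k\ge1$). They are defined in the order $\ell_0,\hat f,\ell_1,\omega_1,\ell_2,\omega_2,\dots$ The labelings are required to satisfy the following conditions.
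\begin{enumerate}
\item[(L1)] $\ell_k$ is injective on each block of level $k+1$, and on each $d_V$-ball of radius $k+1$.
\item[(L2)] For $k\ge1$, the label $\ell_k(v)$ determines $\ell_{k-1}(v)$ and $D_v$. It determines the local expressions at $v$ of $\hat f,\omega_1,\dots,\omega_{k-1}$, and of the restrictions of $I$ and $\beta_k$ to $M\times B(r_{k-1})\times[k-1,k]$. It also determines the metric $g_v=(f|_{O_v})_*g$ up to an error $1/k$ in the $C^k$ norm.
\end{enumerate}
Such labelings exist: (L1) is a coloring condition, and (L2) asks for finitely many data.

With one basis vector $\mathbf e(a)$ for each value $a$ of $\ell_0$, put
\[
\hat f=\Big(f,\ \sum_v\lambda_v\,\mathbf e(\ell_0(v))\Big)\;.
\]
If $\hat f(x)=\hat f(\bar x)$, then there is a unique bijection $V(x)\to V(\bar x)$, $v\mapsto\bar v$, that preserves $\ell_0$. It satisfies $\lambda_v(x)=\lambda_{\bar v}(\bar x)$.

The \emph{name} of a cell $C$ of level $k$ is the set of labels $\ell_k(B_C)$. There are finitely many names of level $k$. Assign to them points of $\R^l$ in general position, and let $w_C$ be the point assigned to the name of $C$. Since $l=2m+1$, two disjoint sets of at most $m+1$ of these points have disjoint convex hulls. After a dilation, all such pairs of hulls are at distance greater than $6$. Define
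\[
\omega_k:M\times B(r_k)\to\R^l\;,\qquad
\omega_k(x,z)=\sum_{C\ni(x,z)}\psi_{k,\alpha(C)}(I_k(x,z))\,w_C\;.
\]
Locally, $\omega_k$ is a function of $I_k$. So it is constant along $k$-flat sections, and locally independent of $x$ on $M_0$. By the uniform continuity of $I_k$, uniformly close points of the support of $\psi_{k,\alpha}\circ I_k$ lie in the same cell of index $\alpha$. Hence $\omega_k$ is $C^\infty_b$ and of finite type.

In particular, there are only finitely many different sets $S_k(u)=\omega_k(O_u\times B(r_k))$, for $u\in V$. Put
\begin{align*}
A_k(v)&=\{\,w\in\R^l\mid\dist(w,S_k(u))<3\ \text{for some $u$ with $d_V(u,v)\le k+2$}\,\}\;,\\
\Omega_k&=\{\,(x,z,b,w)\in M\times B(r_{k-1})\times\R^l\times\R^l\mid|b|<1,\ w\in A_k(v)\ \text{for some $v\in V(x)$}\,\}\;.
\end{align*}
We abbreviate $\zeta=(z,b,w)$. For $k\ge2$, choose $\epsilon_k\in(0,2^{-k})$ so that $\epsilon_k\|\omega_k\|_{C^k}<2^{-k}$, and $\epsilon_k|w|<2^{-k}$ on all sets $A_k(v)$. Then we have open embeddings
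\[
H_k:\Omega_{k+1}\to\Omega_k\;,\qquad H_k(x,z,b,w)=(x,\,z,\,\epsilon_{k+1}w,\,b+\omega_k(x,z))\;.
\]
Define $\pi_1(x,\zeta)=(\hat f(x),\zeta)$ on $\Omega_1$, and $\pi_{k+1}=\pi_k\circ H_k$ on $\Omega_{k+1}$. Let $U_k=\pi_k(\Omega_k)$. By induction,
\begin{equation}\label{pi_k}
\pi_k(x,z,b,w)=\Big(\hat f(x),\ z,\ \sum_{j=1}^{k-1}L_j\omega_j(x,z)+L_{k-1}b+L_kw\Big)\;,
\end{equation}
where the linear maps $L_j:\R^l\to\R^{2l}$ are given by $L_0b=(b,0)$, $L_1w=(0,w)$ and $L_{j+1}=\epsilon_{j+1}L_{j-1}$.

The next lemma is the purpose of these definitions. It says that a point of $U_k$ remembers all labels up to level $k$.

\begin{lem}\label{l: reading}
Let $(x,\zeta),(\bar x,\bar\zeta)\in\Omega_k$. The following properties hold:
\begin{enumerate}[{\rm(i)}]
\item\label{i: read} If $\pi_k(x,\zeta)=\pi_k(\bar x,\bar\zeta)$, then $\zeta=\bar\zeta$, and the bijection $V(x)\to V(\bar x)$ preserves $\ell_k$.
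\item\label{i: converse} If $\zeta=\bar\zeta$, $f(x)=f(\bar x)$, and $\ell_k(v)=\ell_k(\bar v)$ for some $v\in V(x)$ and $\bar v\in V(\bar x)$, then $\pi_k(x,\zeta)=\pi_k(\bar x,\bar\zeta)$.
\end{enumerate}
\end{lem}

\begin{proof}
The second property follows from (L2) and \eqref{pi_k}. We prove the first one by induction on $k$. To begin with, $z=\bar z$, $w=\bar w$, and the bijection preserves $\ell_{k-1}$. This is clear for $k=1$. For $k>1$ it follows by applying the induction hypothesis to the images of both points by $H_{k-1}$.

Let $v\in V(x)$. There are vertices $u$ and $\bar u$, with $d_V(u,v)\le k+3$ and $d_V(\bar u,\bar v)\le k+3$, such that $w$ is within distance $3$ of both $S_k(u)$ and $S_k(\bar u)$. So a value of $\omega_k$ over $O_u$ and a value over $O_{\bar u}$ are at distance less than $6$. The convex combinations that define these values must involve a common name. Thus there are cells $C$ and $\bar C$ of level $k$ with
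\[
v\in B_C\;,\qquad\bar v\in B_{\bar C}\;,\qquad\ell_k(B_C)=\ell_k(B_{\bar C})\;.
\]
Take $v'\in B_{\bar C}$ with $\ell_k(v')=\ell_k(v)$. Then $\ell_{k-1}(v')=\ell_{k-1}(v)=\ell_{k-1}(\bar v)$, and so $v'=\bar v$ by (L1). Hence $\ell_k(v)=\ell_k(\bar v)$.

The equality $b=\bar b$ is clear for $k=1$. For $k>1$, the induction hypothesis gives $b+\omega_{k-1}(x,z)=\bar b+\omega_{k-1}(\bar x,z)$, and the two values of $\omega_{k-1}$ agree by (L2).
\end{proof}

By Lemma~\ref{l: reading}, every identification made by $\pi_1$ extends to a local diffeomorphism of $\Omega_1$ that preserves $\pi_1$. So the injective restrictions of $\pi_1$ over the sets $O_v$ define a smooth atlas on $U_1$, with finitely many different charts. The resulting space is Hausdorff because it injects continuously into a Euclidean space. Thus $U_1$ is a smooth manifold of dimension $n+m+2l$, the sets $U_1\supset U_2\supset\cdots$ are open in it, and every $\pi_k$ is a local diffeomorphism. The functions $\mu$ and $|d\mu|$ descend to $U_1$.

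For a value $a$ of $\ell_1$, let $D_a$ be the disc that it determines. Let $U^a$ be the set of points $\pi_1(x,\zeta)$ with $x\in O_v$ and $\ell_1(v)=a$. The coordinates $(f(x),\zeta)$ identify $U^a$ with an open subset of $D_a\times\R^{m+2l}$.

For $t\in[k-1,k]$, the submersion $(I_t(x,z),b,w)$ descends from $\Omega_k$ to $U_k$, by Lemma~\ref{l: reading} and (L2). It defines a smooth foliation $\GG_t$ of dimension $n$ on $U_k$. Its plaques are parametrized by $x\mapsto\pi_k(x,z(x),b,w)$, where $z(x)$ is a $t$-flat section. For $t=k$ this defines $\GG_k$ twice, on $U_k$ and on $U_{k+1}$. The two definitions agree because $\omega_k$ is constant along $k$-flat sections.

\begin{prop}\label{p: cutoffs}
There are compact sets $K_k$, with $U_{k+1}\subset K_k\subset U_k$, and smooth functions $\chi_k:U_k\times[k-1,k]\to[0,1]$, such that the following properties hold:
\begin{enumerate}[{\rm(i)}]
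\item $\chi_k(\cdot,t)$ equals $1$ on $U_{k+1}$ and vanishes outside $K_k$. Its lift to $\Omega_k$ is locally independent of $x$ on $M_0$.
\item Every point of $K_k$ is of the form $\pi_k(x,z,b,w)$, with $|z|\le r_{k-1}/2$ and $w\in A_k(v)$ for all $v\in V(x)$.
\item The function $\partial\chi_k/\partial t$, and the derivatives of $\chi_k(\cdot,t)$ of each positive order along the plaques of $\GG_t$, tend uniformly to $0$ as $k\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
For each of the finitely many sets $S=S_k(u)$, choose a smooth function $\gamma_S:\R^l\to[0,1]$, equal to $1$ where $\dist(\cdot,S)\le1$ and to $0$ where $\dist(\cdot,S)\ge2$. Let $\SSS_j(v)$ be the collection of the sets $S_k(u)$ such that $u$ is within distance $j$ of some vertex with label $\ell_k(v)$. Put
\[
\varphi_j(v,w)=1-\prod_{S\in\SSS_j(v)}(1-\gamma_S(w))\;,\qquad
\varphi(v,w)=\frac1k\sum_{j=1}^k\varphi_j(v,w)\;.
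\]
These functions depend on $v$ only through $\ell_k(v)$.

\begin{claim}\label{cl: slow}
If $(x,z,b,w)\in\Omega_k$ and $v,v'\in V(x)$, then $|\varphi(v,w)-\varphi(v',w)|\le1/k$.
\end{claim}

Let $j\le k$, and let $S\in\SSS_j(v)$ satisfy $\gamma_S(w)\ne0$. Write $S=S_k(u)$, with $d_V(u,\bar v)\le j$ and $\ell_k(\bar v)=\ell_k(v)$. Let $\bar x\in O_{\bar v}$ be the point with $f(\bar x)=f(x)$. Then $w\in A_k(\bar v)$, so $(\bar x,\zeta)\in\Omega_k$ and $\pi_k(\bar x,\zeta)=\pi_k(x,\zeta)$. By Lemma~\ref{l: reading}, some vertex of $V(\bar x)$ has label $\ell_k(v')$. It is within distance $j+1$ of $u$, and therefore $S\in\SSS_{j+1}(v')$. This shows that $\varphi_j(v,w)\le\varphi_{j+1}(v',w)$. Claim~\ref{cl: slow} follows by summing over $j$ and exchanging $v$ and $v'$.

Take a smooth $\gamma:\R^l\to[0,1]$, equal to $1$ for $|b|\le1/4$ and to $0$ for $|b|\ge1/2$. By Lemma~\ref{l: reading}, the function
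\[
\beta_k(x,z,t)\,\gamma(b)\sum_v\lambda_v(x)\,\varphi(v,w)
\]
on $\Omega_k\times[k-1,k]$ descends to a smooth function $\chi_k$. It equals $1$ on $H_k(\Omega_{k+1})\times[k-1,k]$. By Claim~\ref{cl: slow}, the derivatives of its last factor with respect to $x$ are $O(1/k)$. So (iii) follows from Definition~\ref{d: slow}-\eqref{i: slow}.

Let $K_k$ be the union, over the pairs of vertices with $d_V(u,v)\le k+1$, of the compact sets
\[
\{\,\pi_k(x,z,b,w)\mid x\in O'_v,\ |z|\le r_{k-1}/2,\ |b|\le1/2,\ \dist(w,S_k(u))\le2\,\}\;.
\]
Each of them is determined by $\ell_k(v)$ and $S_k(u)$. So $K_k$ is compact, and it satisfies (ii).

If $\chi_k(\cdot,t)$ does not vanish at a point, then the proof of Claim~\ref{cl: slow} gives a representative $(\bar x,\zeta)$ of it with $\bar x\in O_{\bar v}$, $d_V(u,\bar v)\le k$ and $\dist(w,S_k(u))<2$. Since $\bar x$ belongs to some $O'_v$, the point is in $K_k$. This completes the proof of (i), and shows that $U_{k+1}\subset K_k$.
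\end{proof}

\section{The limit foliation}\label{s: limit}

Consider the compact set $X=\bigcap_kU_k=\bigcap_kK_k$, and the $C^\infty_b$ map
\[
p(x)=\Big(\hat f(x),\ 0,\ \sum_{j\ge1}L_j\omega_j(x,0)\Big)\;.
\]
By \eqref{pi_k} and the choice of the numbers $\epsilon_j$,
\begin{equation}\label{pi_k to p}
\sup_{(x,\zeta)\in\Omega_k}|\pi_k(x,\zeta)-p(x)|\to0\qquad\text{as $k\to\infty$}\;.
\end{equation}
Note that the manifold topology and the Euclidean topology agree on the compact set $K_1$.

\begin{prop}\label{p: X}
$X$ is a compact $C^\infty$ foliated space. It has a leafwise metric for which $p$ maps each connected component of $M$ isometrically onto a leaf.
\end{prop}

\begin{proof}
For $i>k$, the point $\pi_i(x,0,0,\omega_i(x,0))$ belongs to the compact set
\[
P_k(x)=\{\,\pi_k(x,0,b,w)\mid|b|\le1/4,\ |w-\omega_k(x,0)|\le1\,\}\subset U_k\;.
\]
So $p(x)\in P_k(x)$ for all $k$ by \eqref{pi_k to p}, and hence $p(M)\subset X$. If $x\in O_v$, then $P_k(x)$ is determined by $f(x)$ and $\ell_{k+1}(v)$.

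Let $\ell(v)=(\ell_k(v))_{k\ge0}$, and let $T$ be the closure of $\ell(V)$ in the product of the finite sets of labels. By (L2), the local expressions $p_v$ and $g_v$ depend uniformly continuously on $\ell(v)$, in the $C^\infty$ topology. So they extend to continuous families of maps $p_\tau:D_{\tau_1}\to X$ and of metrics $g_\tau$ on $D_{\tau_1}$, for $\tau=(\tau_k)\in T$. We have $p_\tau(f(x))\in P_k(x)$ whenever $x\in O_v$ and $\ell_{k+1}(v)=\tau_{k+1}$.

\begin{claim}\label{cl: labels}
Suppose that $k_i\to\infty$ and $\pi_{k_i}(x_i,\zeta_i)\to p_\tau(\xi)$. Then, for large $i$, there is a unique $v_i\in V(x_i)$ with $\ell_0(v_i)=\tau_0$, and we have $\ell(v_i)\to\tau$.
\end{claim}

Fix $k$, and take $v$ with $\ell_{k+1}(v)=\tau_{k+1}$. The image by $\pi_k$ of the part of $\Omega_k$ over $O_v$ is a neighborhood of $p_\tau(\xi)$. It contains $\pi_{k_i}(x_i,\zeta_i)$ for large $i$. Then Lemma~\ref{l: reading} gives $v_i$, with $\ell_k(v_i)=\tau_k$. This proves Claim~\ref{cl: labels}.

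In the chart $U^a$, the discs $p_\tau(D_a)$ with $\tau_1=a$ are graphs over $D_a$. They are pairwise disjoint, by Claim~\ref{cl: labels} applied to representatives of a single point at all levels. They also cover $X\cap U^a$. Indeed, by Lemma~\ref{l: reading}, a point of $X\cap U^a$ can be written as $\pi_k(x_k,\zeta_k)$ for all $k$, where $x_k\in O_{v_k}$, $\ell_1(v_k)=a$, and $\ell(v_k)$ converges to some $\tau$. Then the point lies in $p_\tau(D_a)$ by \eqref{pi_k to p}.

Since $T$ is compact, the maps $(\xi,\tau)\mapsto p_\tau(\xi)$ are local parametrizations of $X$. On the overlaps of different charts, the discs and the metrics agree along $p(M)$. By Claim~\ref{cl: labels}, \eqref{overlap} and continuity, they agree everywhere. So they define a foliated structure and a leafwise metric on $X$, and $p$ is a local isometry into the leaves.

As $M$ is complete, each of its components is mapped onto a leaf. Suppose that $p(x)=p(\bar x)$ for two points of the same component. By Lemma~\ref{l: reading}, the bijection $V(x)\to V(\bar x)$ preserves every $\ell_k$. So it is the identity by (L1). Since $f(x)=f(\bar x)$, we get $x=\bar x$.
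\end{proof}

Let $J=(-1/4,1/4)$, with coordinate $h$. The next proposition joins the foliations $\GG_t$, letting $t$ tend to infinity as $X$ is approached. The parameter $t$ must be constant on each leaf, whereas the functions $\chi_k$ that measure the closeness to $X$ are only almost constant. The coordinate $h$ absorbs the difference.

\begin{prop}\label{p: limit}
Let $k_0$ be large enough, let $U=U_{k_0}$, and let $\FF_0$ be the smooth foliation of $U\times J$ by the products of the leaves of $\GG_{k_0}$ with points. There is a $C^{\infty,0}$ foliation $\FF$ of dimension $n$ on $U\times J$ such that the following properties hold:
\begin{enumerate}[{\rm(i)}]
\item The product of any leaf of $X$ with any point of $J$ is a leaf of $\FF$.
\item $\FF$ agrees with $\FF_0$ outside $K_{k_0+1}\times J$, and also where $|d\mu|<2\mu_0$.
\item $|dh|<\mu_0/50$ along the leaves, for the metric induced by $f$.
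\end{enumerate}
\end{prop}

\begin{proof}
Take a smooth nondecreasing function $\theta:\R\to\R$ that vanishes on $\ol J$ and satisfies $\theta(c+1)=\theta(c)+1$. For $k>k_0$ and $(y,h)\in U_k\times J$, consider the equation
\[
h=c-(k-1)-\chi_k(y,\theta(c))\;,\qquad k-\tfrac54<c<k+\tfrac14\;.
\]
If $k_0$ is large, the right-hand side has positive derivative with respect to $c$, by Proposition~\ref{p: cutoffs}-(iii). It is at most $-1/4$ at the left end point and at least $1/4$ at the right one. So there is a unique solution $c_k(y,h)$, and it is smooth. In the coordinates of $\Omega_k$, the map
\[
\big(c_k,\ I(x,z,\theta(c_k)),\ b,\ w\big)
\]
is a local diffeomorphism in the variables $(\zeta,h)$ for fixed $x$. It therefore defines a smooth foliation of $U_k\times J$.

Outside $K_k\times J$ we have $c_k=k-1+h$, and this foliation is the product of $\GG_{k-1}$ with points. On $U_{k+1}\times J$ we have $c_k=k+h$, and it is the product of $\GG_k$ with points. Use this foliation and the function $c_k$ on $(U_k\sm K_{k+1})\times J$ for each $k>k_0$. Use $\FF_0$ and the function $k_0+h$ on $(U\sm K_{k_0+1})\times J$. These choices agree on the overlaps. They define a smooth foliation $\FF$ of $(U\sm X)\times J$, with a first integral $c$ that tends uniformly to infinity at $X\times J$. On $X\times J$, define $\FF$ by (i).

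Let us describe a level set of $c$, with value in $[k-3/4,k+1/4]$ for some $k>k_0$. Put $t=\theta(c)\in[k-1,k]$. Extending $\chi_{k+1}$ by zero, define on $U_k$
\[
h_c=\begin{cases}
c-(k-1)-\chi_k(\cdot,t)&\text{if $c\le k-1/4$}\\
c-(k-1)-\chi_k(\cdot,k)-\chi_{k+1}(\cdot,k)&\text{if $c>k-1/4$}\;.
\end{cases}
\]
In the second case $t=k$. The level set is the part of the graph of $h_c$ that lies in $U_k\times J$, and its leaves are the lifts of the leaves of $\GG_t$. It lies over $K_k$, because $h_c\ge1/4$ outside $K_k$. By Proposition~\ref{p: cutoffs}-(iii), the derivatives of $h_c$ along $\GG_t$ tend uniformly to $0$ as $k\to\infty$. The remaining level sets are given by $h=c-k_0-\chi_{k_0+1}(\cdot,k_0)$. This proves (iii) for large $k_0$.

Property (ii) holds because $I$, $\omega_j$ and $\chi_j$ are locally independent of $x$ on $M_0$. Over that set, the coordinates $\zeta$ of $\Omega_1$ and the function $h$ are locally constant on the leaves of both foliations.

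It remains to show that $\FF$ is a $C^{\infty,0}$ foliation around a point $(p_\tau(\xi),h_0)$ of $X\times J$. We work in the chart $U^a\times J$, where $a=\tau_1$.

\begin{claim}\label{cl: plaques}
Through every point close enough to $(p_\tau(\xi),h_0)$ there passes a plaque of $\FF$ that is a graph over $D_a$. These plaques converge to $(p_\tau,h_0)$ in the $C^\infty$ topology as the point tends to $(p_\tau(\xi),h_0)$.
\end{claim}

For the points of $X\times J$, this was shown in the proof of Proposition~\ref{p: X}. For another point $(y,h)$, let $c$, $k$ and $t$ be as above; note that $k\to\infty$ as $y\to p_\tau(\xi)$. Since $y\in K_k$, we can write $y=\pi_k(x_0,z_0,b,w)$ as in Proposition~\ref{p: cutoffs}-(ii). By Claim~\ref{cl: labels}, $x_0\in O_v$ for a vertex $v$ with $\ell(v)$ close to $\tau$. We have $w\in A_k(v)$.

Continue the $t$-flat section $z(x)$ through $(x_0,z_0)$ along paths of bounded length in $O_v$. For large $k$, the function $h_c$ varies so little along it that its values remain in $J$. So $\pi_k(x,z(x),b,w)$ remains in $K_k$, and therefore $|z(x)|\le r_{k-1}/2$. Thus the section never approaches the boundary of $\Omega_k$, and it extends to the whole disc $O_v$. The required plaque is the lift to the graph of $h_c$ of the map
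\[
x\mapsto\pi_k(x,z(x),b,w)\qquad(x\in O_v)\;.
\]

Compare this map with $p|_{O_v}$, using \eqref{pi_k}. As $k\to\infty$, the section $z(x)$ tends to $0$ in the $C^\infty$ topology, by Definition~\ref{d: slow}-\eqref{i: slow}. So $\omega_j(x,z(x))-\omega_j(x,0)$ tends to $0$ in the $C^\infty$ topology for each $j$. For $i\le j<k$, the $C^i$ norm of $L_j\omega_j(x,z(x))$ is $O(2^{-j})$, with a constant depending only on $i$. The constant $L_{k-1}b+L_kw$ tends to $0$. So the difference of the two maps tends to $0$ in every $C^i$ norm. Moreover $p_v\to p_\tau$, and $h_c\to h_0$ in the $C^\infty$ topology on the plaque. This proves Claim~\ref{cl: plaques}.

Now let $T'$ be a small neighborhood of $(p_\tau(\xi),h_0)$ in the fiber of $U^a\times J$ over $\xi$. Send each pair $(\xi',y')\in D_a\times T'$ to the point over $\xi'$ of the plaque through $y'$. This map and all of its derivatives with respect to $\xi'$ are continuous. Where $y'\in X\times J$ this is Claim~\ref{cl: plaques}, and elsewhere it follows from the smoothness of $\FF$. The map is injective because different plaques over $D_a$ are disjoint. By invariance of domain, it is a $C^{\infty,0}$ parametrization of an open set.
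\end{proof}

\section{Realization in closed manifolds}\label{s: realization}

Lemma~\ref{l: closing} does not apply directly to $U\times J$, because $\FF$ differs from $\FF_0$ near the ends of $J$. A preliminary doubling corrects this. The function $\mu$ was introduced so that the tangencies created by the doubling occur only where both foliations agree.

\begin{proof}[Proof of Theorem~\ref{t: slow}]
With the notation of Proposition~\ref{p: limit}, let $G=\mu+100\,h^2-2$ on $U\times J$. By property (iii) there, the differential of $100\,h^2$ along the leaves of $\FF$ has norm less than $\mu_0$. It vanishes along the leaves of $\FF_0$. So $dG$ does not vanish on the leaves of either foliation where $|d\mu|>\mu_0$. Hence
\[
Z=\{\,(y,h,s)\in U\times J\times\R\mid G(y,h)+s^2=0,\ \text{and $s\ne0$ or $|d\mu(y)|>\mu_0$}\,\}
\]
is a smooth manifold, and its projection to $U\times J$ is transverse to $\FF$ and to $\FF_0$. The pull-backs are a $C^{\infty,0}$ foliation and a smooth foliation of $Z$, of dimension $n$ and codimension $m+2l+1$.

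By Proposition~\ref{p: limit}-(ii), these pull-backs agree outside the set
\[
\{\,(y,h,s)\mid G(y,h)+s^2=0,\ y\in K_{k_0+1},\ |d\mu(y)|\ge2\mu_0\,\}\;.
\]
This is a compact subset of $Z$, since $G\le0$ implies $|h|\le\sqrt3/10<1/4$. Moreover the map $y\mapsto(y,0,\sqrt{2-\mu(y)})$ embeds the foliated space $X$ as a compact saturated subset of $Z$.

Apply Lemma~\ref{l: closing} to the union of these two compact sets. We get a closed smooth manifold $W$ with a $C^{\infty,0}$ foliation of codimension $m+2l+2=5m+4$, which contains $X$ as a saturated subset. The leafwise metric of $X$ extends to $W$ by Lemma~\ref{l: metric}. By Proposition~\ref{p: X}, every connected component of $M$ is isometric to a leaf.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t: surfaces}, \ref{t: asdim} and~\ref{t: Hadamard}]
Theorems~\ref{t: asdim} and~\ref{t: Hadamard} follow from Theorem~\ref{t: slow} and Propositions~\ref{p: asdim} and~\ref{p: Hadamard}. A closed surface is a leaf of a product foliation, and an open one is realizable by Proposition~\ref{p: surfaces} and Theorem~\ref{t: Hadamard}.

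For the last assertion of Theorem~\ref{t: surfaces}, let $M$ be the disjoint union of one surface from each isometry class with the given bounds. The bounds in Proposition~\ref{p: surfaces} are common to all components. So the proof of Proposition~\ref{p: Hadamard}, applied to the disjoint union $Y$ of the corresponding quotients of $\Hyp^3$, gives a slow system on $M$. The proof of Theorem~\ref{t: slow} then realizes all components of $M$ in the same closed manifold.
\end{proof}

\section{Open problems}

The proof of Theorem~\ref{t: surfaces} rests on uniformization, which is not available in higher dimension.

\begin{quest}
Is every connected Riemannian $3$-manifold of bounded geometry realizable? Does it have a slow system?
\end{quest}

No attempt was made to minimize the codimension. For surfaces, codimension one is excluded by \cite{Sch1}.

\begin{quest}
What is the least codimension in which all surfaces of bounded geometry are realizable?
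\end{quest}

By \cite{AH,Zeghib}, the holonomy cannot be of class $C^1$ in general. This leaves room for intermediate regularity.

\begin{quest}
Can the foliations of Theorems~\ref{t: surfaces} and~\ref{t: asdim} be chosen with H\"older continuous holonomy? Can the given manifold always be realized as a leaf with trivial holonomy?
\end{quest}

\end{document}
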